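\documentclass[12pt,oneside]{article}

\usepackage{amssymb,amsfonts,amsmath,amsthm}
\allowdisplaybreaks[3]

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{rems}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hs}{\mathcal{H}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\ipd}[2]{\langle{#1},{#2}\rangle}
\newcommand{\jb}[1]{\langle{#1}\rangle}

\title{Asymptotics for the Eigenvalues of a Torus in a Magnetic Field,
and the Bethe--Sommerfeld Problem with Non-Zero Flux}
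\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For the Schr\"odinger operator on a flat two-dimensional torus $\T$, with any
smooth magnetic field of non-zero flux, we prove that
$N(\lambda)=\abs\T\lambda/4\pi+W(\sqrt\lambda)\lambda^{1/4}+O(\lambda^{1/6+\epsilon})$,
where $W$ is an explicit uniformly almost periodic function. Thus the analogue
of Hardy's conjecture for the circle problem holds for every such field. If the
field has positive mean on each closed geodesic then the remainder is bounded,
and we find the best asymptotic bound. If in addition the flux is one quantum,
the individual eigenvalues have a complete asymptotic expansion. As a
consequence, an open dense set of periodic fields in the plane with a given
non-zero rational flux produce only finitely many spectral gaps, although some
non-constant fields produce infinitely many.
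\end{abstract}

\section{Introduction}

The magnetic Schr\"odinger operator on a flat torus $\T=\R^2/\Gamma$ is
\[
H=(D-A)^2+V,\qquad A=A_0+a,\qquad A_0(x)=\tfrac b2(-x_2,x_1),
\]
where $D=-i\nabla$, $b>0$, and $a$, $V$ are real, smooth and $\Gamma$-periodic.
The field $B=b+\curl a$ is an arbitrary smooth periodic function with mean $b$.
We suppose that the flux $p=b\abs\T/2\pi$ is an integer. Then $H$ acts in the
space $\Hs$ of locally square integrable functions satisfying
\[
u(x+\gamma)=\chi(\gamma)\,e^{ib\,\gamma\wedge x/2}\,u(x),\qquad\gamma\in\Gamma.
\]
Here $\gamma\wedge x=\gamma_1x_2-\gamma_2x_1$, and $\chi(\gamma)=(-1)^{pm_1m_2}$
if $\gamma$ has coordinates $m_1,m_2$ in a fixed basis of $\Gamma$. This covers
every smooth connection on a Hermitian line bundle of degree $p$. Denote the
eigenvalues by $\lambda_0\le\lambda_1\le\dots$, and let $N(\lambda)$ be the
number which do not exceed $\lambda$. When $a$ and $V$ vanish they are the
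Landau levels $b(2n+1)$, each with multiplicity $p$.

If $a=0$ and $p=1$ then $H$ is a one-dimensional harmonic oscillator with a
quasi-periodic perturbation of the type studied by Elton \cite{E1} (see also
\cite{KKP}). He showed that $\lambda_n$ differs from $b(2n+1)$ by the mean
$\overline V$ of $V$, plus $n^{-1/4}$ times a quasi-periodic function of
$\sqrt n$, plus a smaller error. Our aim is to find the corresponding
asymptotics when the field varies. A typical eigenvalue then moves across
about $n^{1/4}$ Landau levels, so one cannot expand about an unperturbed
eigenvalue.

\medskip

For $\gamma\in\Gamma$ the closed geodesic through $x$ in the class $\gamma$ has
mean field and holonomy
\[
B_\gamma(x)=\int_0^1B(x+s\gamma)\,ds,\qquad
h_\gamma(x)=\chi(\gamma)\exp i\Bigl(b\,\gamma\wedge x-\int_0^1\gamma\cdot a(x+s\gamma)\,ds\Bigr).
\]
Put $I_\gamma=\int_\T h_\gamma\,dx$, so that $I_{-\gamma}=\overline{I_\gamma}$, and
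\begin{equation}
\label{W:eq}
W(r)=\frac1{\sqrt{2\pi^3}}\sum_{\gamma\in\Gamma\setminus\{0\}}
I_\gamma\abs\gamma^{-3/2}\cos\Bigl(\abs\gamma r-\frac{3\pi}4\Bigr).
\end{equation}
Because the flux is non-zero this series converges absolutely
(Lemma \ref{hol:lem}). Our first result needs no further assumption on the field.

\begin{thm}
\label{gen:thm}
For every $\epsilon>0$, as $\lambda\to\infty$,
\[
N(\lambda)=\frac{\abs\T}{4\pi}\,\lambda+W(\sqrt\lambda)\,\lambda^{1/4}
+O(\lambda^{1/6+\epsilon}).
\]
\end{thm}

Call $B$ \emph{controlled} if $B_\gamma(x)>0$ for all $x$ and all $\gamma\ne0$.
Every positive field is controlled. For controlled fields $W$ is smooth with
bounded derivatives, and we set
\[
F(\lambda)=\frac{\abs\T}{4\pi}(\lambda-\overline V)+W(\sqrt\lambda)\,\lambda^{1/4},
\qquad\text{noting that}\quad\frac{\abs\T}{4\pi}=\frac p{2b}.
\]

\begin{thm}
\label{con:thm}
Suppose $B$ is controlled. Then, as $n\to\infty$,
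\begin{equation}
\label{block:eq}
\lambda_{n+p}-\lambda_n=2b+o(1)\quad\text{and}\quad
\frac1p\sum_{j=0}^{p-1}F(\lambda_{n+j})=n+\frac p2+o(1).
\end{equation}
Consequently $\abs{N(\lambda)-F(\lambda)}\le p/2+o(1)$.
\end{thm}

The Landau levels show that $p/2$ cannot be reduced.

\begin{thm}
\label{one:thm}
Suppose $B$ is controlled and $p=1$, and put $\mu=b(2n+1)$. Then there is a
complete asymptotic expansion
\[
\lambda_n\;\sim\;\mu+\sum_{j=-1}^\infty W_j(\sqrt\mu)\,\mu^{-j/4},
\]
in which each $W_j$ is uniformly almost periodic. The first coefficients are
$W_{-1}=-2bW$ and $W_0=\overline V+2b^2WW'$.
\end{thm}

For a constant field $W=0$, and the term found in \cite{E1} is the one with $j=1$.

With no field at all, the remainder in Weyl's law on $\T$ is the error term of
the circle problem, and the series \eqref{W:eq} is no longer absolutely
convergent. For $\Gamma=\Z^2$ that error is not $O(\lambda^{1/4})$ \cite{Ha}.
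The conjectured bound $O(\lambda^{1/4+\epsilon})$ is open, and Huxley's exponent
$131/416$ \cite{Hu} has been improved only slightly. Almost periodic second
terms of order $\lambda^{1/4}$ are known there, and for certain integrable
surfaces, in a mean square sense \cite{HB,KMS}. For a variable magnetic field
the general theory \cite{DG} gives the remainder $o(\lambda^{1/2})$, and we know
of no earlier bound of order $\lambda^{1/4}$. That order is exact whenever $W\ne0$.

\medskip

These asymptotics apply to the Bethe--Sommerfeld problem, which asks whether a
periodic operator has only finitely many spectral gaps. The answer is positive
for periodic electric potentials \cite{DT,P}, for periodic magnetic fields of
zero flux \cite{M,PS}, and for a constant field of rational flux in three
dimensions \cite{E2}. In the plane it is negative for a non-zero constant
field. As far as we know, variable fields of non-zero flux in the plane have not
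been treated.

Let $B$ and $V$ have period lattice $\Gamma_0$, with flux $p/q$ per cell in
lowest terms, and let $\Gamma\subset\Gamma_0$ have index $q$. Replacing $a$ by
$a+k$, with $k\in\R^2$, multiplies $I_\gamma$ by $e^{-ik\cdot\gamma}$. We write
$\lambda_n(k)$, $N(\lambda,k)$ and $W(r,k)$ for the resulting quantities. The
spectrum of $(D-A)^2+V$ in $L^2(\R^2)$ is the union of the bands
$\{\lambda_n(k)\,|\,k\in\R^2\}$. Put
\[
\osc W(r)=\max_kW(r,k)-\min_kW(r,k),\qquad
\beta=\liminf_{r\to\infty}\,r^{1/2}\osc W(r).
\]

\begin{thm}
\label{bs:thm}
The following hold for the operator in $L^2(\R^2)$.
\begin{enumerate}
\item[(i)] Suppose that $B$ is not controlled, or that $I_\gamma I_{2\gamma}\ne0$
for some $\gamma\ne0$. Then there are finitely many gaps. Indeed, for some $c>0$
and all large $\lambda$, the interval
$[\lambda-c\lambda^{1/4},\lambda+c\lambda^{1/4}]$ lies in a single band. The
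second condition holds on an open dense set of smooth $\Gamma_0$-periodic fields
with mean $b$.
\item[(ii)] Suppose that $B$ is controlled. If $\beta>p$ there are finitely many
gaps. If $p=1$ and $\beta<1$ there are infinitely many.
\item[(iii)] There are positive analytic $\Z^2$-periodic fields, depending on
both variables and arbitrarily close to a constant, which give infinitely many
gaps for every smooth $\Z^2$-periodic $V$.
\end{enumerate}
\end{thm}

\begin{rems}
For flux $1/q$ this decides the question for every smooth field, except when
$\beta=1$. It does not decide it for controlled fields with $p\ge2$ and
$\beta\le p$, and it says nothing about irrational flux. We do not claim that the
exponent $1/6$ is optimal. By the min-max principle, Theorems \ref{gen:thm} and
\ref{bs:thm}(i) extend to bounded measurable $V$, since $W$ is H\"older
continuous of order $1/2$.
\end{rems}

The proofs combine two ranges of time. Sections \ref{hol:sec} and
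\ref{heat:sec} use a heat parametrix at complex times to follow a particle of
energy $R^2$ over distances up to nearly $R^{1/3}$. This produces $W$. Section
\ref{prop:sec} shows that over longer distances the field turns the velocity too
far for the particle to return to its initial state. The exceptions are a few
narrow sectors of directions, and complete revolutions. The theorems are deduced
in Sections \ref{gen:sec}--\ref{bs:sec}.

Several ingredients come from earlier work. Holonomy integrals of this kind are
wave trace invariants \cite{G,GGKW}. The control condition is the one under
which Morin and Rivi\`ere \cite{MR} proved quantum unique ergodicity. Combining
long time propagation with a Tauberian argument is a standard method
\cite{I,Vo}. Closing gaps by means of the Fourier coefficients of
$N(\lambda,\cdot)$ goes back to \cite{DT}. For a weak modulation in one variable,
oscillating band widths appear in first order perturbation theory in \cite{PV}.

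\begin{notation}
The letters $C$ and $c$ stand for positive constants, which can always be chosen
uniformly for bounded $k$. We write $\jb x=(1+\abs x^2)^{1/2}$, and $\phi_n$ for
orthonormal eigenfunctions. Fix $\epsilon\in(0,1/24)$ and, for a large parameter
$R$, put
\[
\Delta=R^{2/3+2\epsilon},\qquad L=R^{1/3-3\epsilon}.
\]
We say $\mu$ is \emph{near} $R^2$ if $\abs{\mu-R^2}\le CR$, for any fixed $C$.
For a Schwartz function $\sigma$ we put $\sigma_d(\mu)=d^{-1}\sigma(\mu/d)$. If
$d\le\Delta$, the tails of $\sigma_d$ beyond distance $R$ contribute
$O(R^{-\infty})$ to all the convolutions below, and are dropped without comment.
Finally $\rho$ is a fixed real even Schwartz function whose Fourier transform
$\hat\rho$ is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$.
\end{notation}

\section{Estimates for Holonomy Integrals}
\label{hol:sec}

Let $P(x,y)=\exp(i\int_y^xA)$, the integral being along the straight segment.
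Conjugation by $P(\cdot,y)$ turns $H$ into $H_y=(D_x-\mathcal A(x,y))^2+V(x)$,
where
\[
\mathcal A(x,y)=(-w_2,w_1)\int_0^1sB(y+sw)\,ds,\qquad w=x-y.
\]
Note that $w\cdot\mathcal A=0$. Define $u_0=1$ and
\[
u_j(x,y)=-\int_0^1s^{j-1}(H_yu_{j-1})(y+sw,y)\,ds,
\]
so that $(j+w\cdot\nabla_x)u_j=-H_yu_{j-1}$. These functions are unchanged when
$x$ and $y$ are translated by the same lattice vector, and $u_1(x,x)=-V(x)$.
Every derivative of $\mathcal A$ is $O(\jb w)$, so induction gives
\begin{equation}
\label{uj:eq}
\abs{\partial_{x,y}^\alpha u_j(x,y)}\le C_{j,\alpha}\jb{x-y}^{2j}
\quad\text{for all $\alpha$}.
\end{equation}
For $z\in\R^2$ set
\begin{gather*}
m_{\gamma,z}(x)=e^{-iz\cdot A_0(x)}P(x+z,x+\gamma)\overline{P(x,x+\gamma)},\\
I_{\gamma,j}(z)=\int_\T h_\gamma(x)\,m_{\gamma,z}(x)\,u_j(x+z,x+\gamma)\,dx.
\end{gather*}
We abbreviate $I_{\gamma,j}(0)$ to $I_{\gamma,j}$. Then $I_{\gamma,0}=I_\gamma$,
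$I_{0,0}=\abs\T$ and $I_{0,1}=-\abs\T\overline V$.

\begin{lem}
\label{hol:lem}
There is a finite union $\mathcal E$ of lines through $0$, which is empty if $B$
is controlled, with the following property. If $\abs z\le1$ and
$\abs z\abs\gamma\le1$ then
\[
\abs{I_{\gamma,j}(z)}\le C_j\jb\gamma^{2j}\ \ \text{for all $\gamma$},\qquad
\abs{I_{\gamma,j}(z)}\le C_{j,M}\jb\gamma^{-M}\ \ \text{for $\gamma\notin\mathcal E$ and all $M$}.
\]
Also $I_{0,0}(z)=\abs\T+O(\abs z)$.
\end{lem}

\begin{proof}
By Stokes' theorem $m_{\gamma,z}(x)$ is the product of
$\exp(i\int_0^1z\cdot a(x+sz)\,ds)$ and the exponential of $\pm i$ times the flux
through the triangle with vertices $x$, $x+z$, $x+\gamma$. Hence it is periodic,
its derivatives are uniformly bounded, and $m_{0,z}=1+O(\abs z)$. With
\eqref{uj:eq} this gives the first and last claims.

Differentiating the definition of $h_\gamma$ in a direction $v$ gives
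\begin{equation}
\label{dh:eq}
\partial_vh_\gamma=i(\gamma\wedge v)B_\gamma h_\gamma.
\end{equation}
For $\gamma\ne0$ the function $B_\gamma$ is the part of the Fourier series of $B$
with frequencies orthogonal to $\gamma$. Thus $B_\gamma\ge b/2$ unless $\gamma$
is orthogonal to one of finitely many non-zero frequencies. These frequencies
define $\mathcal E$. If $B$ is controlled then $B_\gamma\ge c$ on the remaining
finitely many lines as well, and we take $\mathcal E$ empty. The derivatives of
$B_\gamma$ are bounded uniformly in $\gamma$. So each integration by parts, using
\eqref{dh:eq} with $v\perp\gamma$, gains a factor $\abs\gamma^{-1}$.
\end{proof}

\section{Heat Trace Estimates}
\label{heat:sec}

For $r\ge0$ define $E(r,\mu)=2r^{-1}\sqrt\mu\,J_1(r\sqrt\mu)$ if $\mu>0$, with
$E(0,\mu)=\mu$, and $E(r,\mu)=0$ if $\mu\le0$. Let $E^{(j)}$ be its $j$-th
distributional derivative in $\mu$. Then $E^{(1)}=J_0(r\sqrt\mu)$ for $\mu>0$, and
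the Laplace transform of $E^{(j+1)}$ is $\tau^{j-1}e^{-r^2/4\tau}$. The
recurrence relations and large argument bounds for Bessel functions give
\begin{equation}
\label{bes:eq}
\abs{E^{(j)}(r,\mu)}\le C_jR^{1/2}r^{-3/2}(r/R)^j
\quad\text{for $r\ge c$ and $\mu$ near $R^2$}.
\end{equation}
We also need the unitary operators $M_z=e^{iz\cdot(D-A_0)}$ on $\Hs$, which are
given by $M_zu(x)=e^{-iz\cdot A_0(x)}u(x+z)$.

\begin{prop}
\label{short:prop}
Suppose $f$ is supported in $\abs\mu\le2R^2$ and $\abs{f^{(l)}}\le C_l\Delta^{-l}$
for all $l$. Given $M$, for every sufficiently large $m$ and all
$\abs z\le R^{-1/3}$ we have
\[
\Tr M_zf(H)=\frac1{4\pi}\sum_{j=0}^m\ \sum_{\abs\gamma\le R^{1/3}}
I_{\gamma,j}(z)\,\bigl\langle E^{(j+1)}(\abs{\gamma-z},\cdot),f\bigr\rangle+O(R^{-M}).
\]
\end{prop}

\begin{proof}
For $\operatorname{Re}\tau>0$ let $K(\tau)$ act on $\Hs$ by integration over
$\R^2$ against the kernel
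\[
\frac{e^{-\abs w^2/4\tau}}{4\pi\tau}\,P(x,y)\sum_{j=0}^m\tau^ju_j(x,y).
\]
By the equations for the $u_j$, the operator $K'(\tau)+HK(\tau)$ has a kernel of
the same form, with the sum replaced by $\tau^mH_yu_m$. Also $K(s\tau)u\to u$ as
$s\to0^+$ for smooth $u$. Therefore
\begin{equation}
\label{duh:eq}
K(\tau)-e^{-\tau H}=\tau\int_0^1e^{-(1-s)\tau H}(K'+HK)(s\tau)\,ds.
\end{equation}
Take $\tau=R^{-2}+it$ with $\abs t\le R^{-2/3-\epsilon}$, and put
$T=R^{1/3-\epsilon}$. For $0<s\le1$ we have
\begin{equation}
\label{gauss:eq}
\abs{e^{-\abs w^2/4s\tau}}\le e^{-\abs w^2/16T^2}.
\end{equation}
By \eqref{uj:eq}, the kernel of $(K'+HK)(s\tau)$ and its first two covariant
derivatives in $x$ are bounded by
$C\abs\tau^{m-3}\jb w^{2m+4}e^{-\abs w^2/16T^2}$. After summing over the lattice,
the corresponding kernels on $\T$ are bounded by
\[
C\abs\tau^{m-3}T^{2m+6}\le CR^{4-3\epsilon m}.
\]
The resolvent of $H$ is Hilbert--Schmidt, so this also bounds the trace norm of
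$(K'+HK)(s\tau)$, and hence that of \eqref{duh:eq}. Integrating the kernel of
$M_zK(\tau)$ over the diagonal of $\T\times\T$ now gives
\begin{equation}
\label{theta:eq}
\Tr M_ze^{-\tau H}=\frac1{4\pi}\sum_{j=0}^m\ \sum_{\abs\gamma\le R^{1/3}}
I_{\gamma,j}(z)\,\tau^{j-1}e^{-\abs{\gamma-z}^2/4\tau}+O(R^{4-3\epsilon m}).
\end{equation}
The terms with $\abs\gamma>R^{1/3}$ have been discarded using \eqref{gauss:eq}.

Fourier inversion applied to $f(\mu)e^{\mu/R^2}$ gives
$f(\mu)=\int\varphi(t)e^{-\tau\mu}\,dt$, with
$\abs{\varphi(t)}\le C_lR^2\jb{\Delta t}^{-l}$ for every $l$. Both the trace and
the double sum in \eqref{theta:eq} are polynomially bounded in $R$ and $t$. So
the range $\abs t>R^{-2/3-\epsilon}$, where $\Delta\abs t>R^\epsilon$, contributes
$O(R^{-\infty})$. Integrating \eqref{theta:eq} against $\varphi$ gives the result.
\end{proof}

If $B$ is controlled we define, for $m\ge1$ and large $\mu$,
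\[
F_m(\mu)=\frac1{4\pi}\sum_{j=0}^m\sum_{\gamma\in\Gamma}I_{\gamma,j}E^{(j)}(\abs\gamma,\mu).
\]
Lemma \ref{hol:lem}, \eqref{bes:eq} and the asymptotics of $J_1$ show that
$F_m=F+O(\mu^{-1/4})$, and that
\begin{equation}
\label{Fm:eq}
F_m'=\frac p{2b}+O(\mu^{-1/4}),\qquad F_m^{(l)}=O(\mu^{1/4-l/2})\quad(l\ge2).
\end{equation}
We extend $F$ and $F_m$ to smooth functions on $\R$ which vanish for $\mu<0$.

\begin{prop}
\label{smooth:prop}
For $\mu$ near $R^2$ we have $N(\mu+\Delta)-N(\mu)\le C\Delta$ and
\begin{equation}
\label{smooth:eq}
N*\rho_\Delta(\mu)=\frac p{2b}\,\mu+W(\sqrt\mu)\,\mu^{1/4}+O(R^{1/3+\epsilon}).
\end{equation}
If $B$ is controlled then $N*\rho_\Delta(\mu)=F_m(\mu)+O(R^{-m-1/2})$ for each $m\ge1$.
\end{prop}

\begin{proof}
Lemma \ref{hol:lem} and \eqref{bes:eq} give, for $\abs z\le R^{-1/3}$,
\begin{equation}
\label{dens:eq}
\sum_{0<\abs\gamma\le R^{1/3}}\abs{I_{\gamma,j}(z)E^{(j+1)}(\abs{\gamma-z},\mu)}
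\le CR^{-1/2}\sum_{1\le l\le CR^{1/3}}l^{-1/2}\le CR^{-1/3}.
\end{equation}
The first claim follows from Proposition \ref{short:prop}, with $z=0$ and $f$ a
non-negative bump function of width comparable to $\Delta$.

Next take $f=1_{(-\infty,\mu]}*\rho_\Delta$, cut off smoothly on the scale $R^2$
so as to be supported in $[-2R^2,2R^2]$. Up to $O(R^{-M})$ we get
\[
N*\rho_\Delta(\mu)=\frac1{4\pi}\sum_{j=0}^m\ \sum_{\abs\gamma\le R^{1/3}}
I_{\gamma,j}\,E^{(j)}(\abs\gamma,\cdot)*\rho_\Delta(\mu).
\]
The terms with $\gamma=0$ give $p(\mu-\overline V)/2b$. For each $j\ge1$ the other
terms add up to at most
\[
CR^{1/2}\sum_{1\le l\le CR^{1/3}}l^{-3/2}(l^3/R)^j\le CR^{1/3}.
\]
For $j=0$, removing the convolution costs at most
\[
CR^{1/2}\sum_{l\ge1}l^{-3/2}\min\{1,l\Delta/R\}\le C\Delta^{1/2}=CR^{1/3+\epsilon}.
\]
Replacing $J_1$ by its leading asymptotic term costs $O(R^{-1/2})$, and extending
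the sum to all $\gamma$ costs $O(R^{1/3})$. This proves \eqref{smooth:eq}.

If $B$ is controlled, the terms with $\abs\gamma>R^{1/3}$ are $O(R^{-\infty})$.
All moments of $\rho$ of positive order vanish, so Taylor's formula and
\eqref{Fm:eq} give $F_m*\rho_\Delta=F_m+O(R^{-\infty})$. The last claim follows
for large $m$. It then follows for all $m\ge1$, since
$F_{m+1}-F_m=O(R^{-m-1/2})$.
\end{proof}

The final estimate of this section counts the states whose velocity lies in a
narrow sector. Fix $\vartheta\in C_0^\infty(\R)$ with $0\le\vartheta\le1$ and
$\vartheta=1$ on $[-1,1]$. Given a unit vector $e$ and a constant $C_0$, put
\begin{equation}
\label{Qe:eq}
Q_e=\vartheta\bigl(e\cdot(D-A_0)/\Lambda\bigr),\qquad\Lambda=C_0R/L.
\end{equation}
Note that $0\le Q_e\le1$.

\begin{lem}
\label{zone:lem}
For $\mu$ near $R^2$ we have
$\sum_{\abs{\lambda_n-\mu}\le\Delta}\ipd{Q_e\phi_n}{\phi_n}\le C\Delta/L$.
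\end{lem}

\begin{proof}
Write $Q_e=(2\pi)^{-1}\int\hat\vartheta(s)M_{se/\Lambda}\,ds$. The range in which
$z=se/\Lambda$ has $\abs z>R^{-1/3}$ is negligible. On the remaining range apply
Proposition \ref{short:prop}, with $f$ a non-negative bump function of width
comparable to $\Delta$. By \eqref{dens:eq} the terms with $\gamma\ne0$ contribute
$O(\Delta R^{-1/3})$. So do the terms with $\gamma=0$ and $j\ge1$, and so does the
error in $I_{0,0}(z)=\abs\T+O(\abs z)$. What is left is a constant times the
integral of $f(\nu)$ against
\[
\frac1{2\pi}\int\hat\vartheta(s)J_0(s\sqrt\nu/\Lambda)\,ds
=\frac1{2\pi}\int_0^{2\pi}\vartheta(\sqrt\nu\cos\theta/\Lambda)\,d\theta
=O(1/L).\qedhere
\]
\end{proof}

\section{Propagation Estimates}
\label{prop:sec}

We write Weyl symbols as functions of $x$ and $\eta=\xi-A(x)$, periodic in $x$,
and use polar coordinates $\eta=r\omega$ with $\omega=(\cos\theta,-\sin\theta)$.
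The symbol of $H$ is $r^2+V$, and the Hamilton vector field of $r^2$ is
\[
X=2r\,\omega\cdot\partial_x+2B(x)\,\partial_\theta.
\]
For $R^{1/8}\le\ell\le R$ let $S_\ell$ be the class of symbols with
$\abs{\partial_x^\alpha\partial_\eta^{\alpha'}g}\le C_{\alpha,\alpha'}\ell^{-\abs{\alpha'}}$.
This is H\"ormander's class $S(1,\cdot)$ for the constant metric
$\abs{dx}^2+\ell^{-2}\abs{d(\xi-A_0)}^2$, whose Planck function is $O(1/\ell)$.
We use the following facts from \cite[Sections 18.5, 18.6]{Ho}.
\begin{itemize}
\item Operators in $\Op S_\ell$ are uniformly bounded.
\item Products obey the usual expansion, each order gaining $1/\ell$. In
particular commutators lie in $\ell^{-1}\Op S_\ell$, and disjoint supports give a
product which is $O(R^{-\infty})$.
\item If $g\in S_\ell$ and $g\le0$ then $\Op g\le C/\ell$.
\end{itemize}
These operators commute with magnetic translations, so by the Bloch decomposition
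the same facts hold on $\Hs$. If one factor is supported in $r\le CR$, the
$O(R^{-\infty})$ bound also holds in trace norm, because $(H+i)^{-2}$ is trace
class. The symbol of $H$ is the quadratic form $\abs{\xi-A_0}^2$ plus terms of
degree at most one in $\xi-A_0$ with periodic coefficients. Hence, for
$g\in S_\ell$ supported in $r\le CR$,
\begin{equation}
\label{comm:eq}
i[H,\Op g]-\Op(Xg)\in R\ell^{-2}\Op S_\ell.
\end{equation}

\begin{lem}
\label{weight:lem}
Suppose $0<tR\le\ell^2R^{-1/8}$. Let $g_s$, $0\le s\le t$, be real symbols
supported in $r\le CR$, continuous and piecewise smooth in $s$. Suppose that
$g_s$, $(\ell/R)\partial_sg_s$ and $(\ell/R)Xg_s$ are bounded in $S_\ell$, and that
$(\partial_s+X)g_s\le0$. Let $y,\tilde y\in S_\ell$, with $g_0=0$ near the support
of $\tilde y$ and $g_t=1$ near the support of $y$. Then
\[
\norm{\Op(y)\,e^{-itH}\Op(\tilde y)}=O(R^{-\infty}).
\]
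\end{lem}

\begin{proof}
Fix $M$ and put $G_s=M\ln(R)\Op g_s$. Then $\norm{e^{\pm G_s}}$ is polynomially
bounded in $R$. For smooth $u$ the function $v=e^{G_s}e^{-isH}u$ satisfies
\[
\partial_sv=-iHv+\int_0^1e^{\nu G_s}Ye^{-\nu G_s}\,d\nu\;v,
\qquad Y=\partial_sG_s+i[H,G_s].
\]
By \eqref{comm:eq} we have $Y\in(R/\ell)\ln(R)\Op S_\ell$ and
$Y\le CR\ell^{-2}\ln(R)$. Each commutator with $G_s$ gains a factor
$\ell^{-1}\ln(R)$. Taylor expansion in $\nu$, to an order high enough to absorb the
norms of the exponentials, therefore gives
\[
e^{\nu G_s}Ye^{-\nu G_s}=Y+O(R\ell^{-2}\ln^2(R)).
\]
Thus $\partial_s\norm v^2\le CR\ell^{-2}\ln^2(R)\norm v^2$. By the assumption on
$t$ it follows that $\norm{e^{G_t}e^{-itH}e^{-G_0}}\le C$.

The support conditions make $G_0\Op(\tilde y)$ and $\Op(y)(G_t-M\ln(R))$ of order
$O(R^{-\infty})$. Hence $\norm{e^{G_0}\Op(\tilde y)}\le C$ and
$\norm{\Op(y)e^{-G_t}}\le CR^{-M}$. Multiplying the three bounds gives the result.
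\end{proof}

The angle $\theta$ need not increase along the flow, so we correct it. In the
region $R/5\le r\le5R$ set
\[
\Theta=\theta+r^{-1}\phi,\qquad\phi(x,\theta)=\int_0^L(1-s/L)\,B(x+s\omega)\,ds.
\]
Then $\partial_x^\alpha\partial_\theta^j\phi=O(L^{j+1})$, and an integration by
parts gives
\begin{equation}
\label{XTheta:eq}
X\Theta=\frac2L\int_0^LB(x+s\omega)\,ds+\frac{2B}r\,\partial_\theta\phi.
\end{equation}
The last term is $O(L^2/R)=o(1)$.

\begin{lem}
\label{angle:lem}
Given $\delta>0$ there are a finite set $Z$ of angles, invariant under
$\theta\mapsto\theta+\pi$, and a constant $K$ such that, for large $R$,
\[
\abs{X\Theta-2b}\le2b\delta\quad\text{when}\quad\dist(\theta,Z)\ge K/L.
\]
For all $\theta$ we have $\abs{X\Theta}\le C$, and also $X\Theta\ge c$ if $B$ is controlled.
\end{lem}

\begin{proof}
Let $\hat B_\zeta$ be the Fourier coefficients of $B$. The mean of $B$ over the
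segment in \eqref{XTheta:eq} differs from $b$ by at most
\[
\sum_{\zeta\ne0}\abs{\hat B_\zeta}\min\{1,\,2/(L\abs{\zeta\cdot\omega})\}.
\]
Choose finitely many frequencies so that the others contribute at most
$b\delta/4$. Let $Z$ consist of the directions orthogonal to the chosen ones, and
take $K$ large. This proves the first claim, and the upper bound is clear.

Suppose the lower bound fails. Then there are segments, with lengths tending to
infinity, whose normalised measures converge to a probability measure on $\T$
against which $B$ has integral at most $0$. This measure is invariant under
translations in some direction. So it is either the normalised area or an average
of measures on closed geodesics, and $B$ is not controlled.
\end{proof}

Take $Z$ and $K$ from Lemma \ref{angle:lem} with $\delta=1/2$. For each pair of
opposite directions in $Z$ choose a unit normal $e$. Let $Q$ be the sum of the
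corresponding operators \eqref{Qe:eq}, with $C_0=20K$, and put
\[
N^\flat(\mu)=\sum_{\lambda_n\le\mu}\ipd{Q\phi_n}{\phi_n},\qquad
N^\sharp=N-N^\flat,\qquad\Delta'=4bL/K.
\]
Call a Schwartz function $\sigma$ \emph{admissible} if the support of
$\hat\sigma$ is compact and contains no non-zero multiple of $\pi/b$.

\begin{prop}
\label{long:prop}
Let $\mu$ be near $R^2$.
\begin{enumerate}
\item[(a)] If $\hat\sigma\in C_0^\infty(-1,1)$ then
$N^\sharp*\sigma_{\Delta'}(\mu)=N^\sharp*\sigma_{\Delta'}*\rho_\Delta(\mu)+O(R^{-\infty})$.
\item[(b)] If $B$ is controlled and $\sigma$ is admissible then
$N*\sigma(\mu)=N*\sigma*\rho_\Delta(\mu)+O(R^{-\infty})$.
\end{enumerate}
\end{prop}

\begin{proof}
In each case the difference of the two sides is
$\Tr\bigl(\Op(y_0)f(H-\mu)\bigr)$. In (b) we have $y_0=1$, and in (a) $y_0$ is the
symbol of $1-Q$. The function $f$ decays rapidly on the scale $\Delta$. Its
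Fourier transform is supported where $\abs t\ge1/(2\Delta)$, and where
\[
\text{(a)}\quad\abs t\le K/(4bL),\qquad\qquad
\text{(b)}\quad t\ \text{or}\ {-t}\ \text{lies in}\ \operatorname{supp}\hat\sigma.
\]
Let $\psi\in C_0^\infty(1/3,3)$ be real and equal to $1$ on $[1/2,2]$. By
ellipticity, eigenfunctions with $\lambda_n$ near $R^2$ are annihilated up to
$O(R^{-\infty})$ by symbols which vanish for $R/2\le r\le2R$. So we may replace
$y_0$ by $y=y_0\psi(r/R)$. This lies in $S_{R/L}$, and in case (a) it is supported
in $\dist(\theta,Z)\ge4K/L$. It is now enough to prove
\begin{equation}
\label{noreturn:eq}
\Tr\bigl(\Op(y)e^{-itH}\bigr)=O(R^{-\infty})
\end{equation}
uniformly for the times listed above. By complex conjugation we may assume $t>0$.

Put $\kappa=R^{-\epsilon/2}\min\{t,1/L\}$ and $\ell=\kappa R$. Since
$tR\ge R^\epsilon L/2$ we have
\[
L=o(\ell),\qquad L\ell\le R,\qquad\ell\ge R^{1/8},\qquad
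tR/\ell^2\le CR^{-1/3+3\epsilon}\le R^{-1/8}.
\]
The first two relations show that $\Theta-\theta=o(\kappa)$. They also show that
$X\Theta$, and the positive order derivatives of $\Theta/\kappa$, obey the bounds
which define $S_\ell$.

Split $y$ into $O(1/\kappa)$ symbols in $S_\ell$, each supported in a sector
$\abs{\theta-\theta_0}\le\kappa$. For such a piece $y'$ choose
$\tilde y\in S_\ell$ which equals $1$ near its support, and is supported where
$\abs{\theta-\theta_0}\le2\kappa$ and $R/4<r<4R$. By cyclicity,
$\Tr(\Op(y')e^{-itH})$ equals $\Tr(\Op(y')e^{-itH}\Op(\tilde y)^2)$ up to
$O(R^{-\infty})$. The trace norm of $\Op\tilde y$ is polynomially bounded. So
\eqref{noreturn:eq} will follow once we construct a weight for Lemma
\ref{weight:lem}.

Use Lemma \ref{angle:lem} with $\delta=1/2$ in case (a), and with $\delta$ small
in case (b). Define curves $\theta_\pm(s)$ by $\theta_\pm(0)=\theta_0\pm4\kappa$ and
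\[
\dot\theta_\pm=2b(1\pm\delta)\quad\text{while}\quad\dist(\theta_\pm,Z)\ge2K/L.
\]
In case (a) the curves stay in this region up to time $t$. In case (b), outside
this region, let $\dot\theta_-$ and $\dot\theta_+$ be positive constants bounding
$X\Theta$ from below and above. In both cases $\theta_-<\theta_+$. Moreover
$X\Theta\le\dot\theta_+$ when $\theta$ is within $2\kappa$ of $\theta_+$, and
$X\Theta\ge\dot\theta_-$ when $\theta$ is within $2\kappa$ of $\theta_-$. Also
\[
\theta_-(t)-\theta_0\ge ct-4\kappa,\qquad
\theta_\pm(s)=\theta_0+2b(1\pm\delta)s+O(1/L).
\]
Recall that $\kappa=o(t)$. In case (a) we have $t=o(1)$. In case (b), $2bt$ is
bounded and stays away from the positive multiples of $2\pi$, so $\delta$ can be
chosen depending only on $\sigma$ to give the following. The intervals
$[\theta_-(s),\theta_+(s)]$ have length less than $\pi$, and the one with $s=t$ is
at distance at least $4\kappa$ from $\theta_0+2\pi\Z$.

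Let $\Xi$ be a smooth non-decreasing function which is $0$ on $(-\infty,0]$ and
$1$ on $[1,\infty)$. Let $\psi_1\in C_0^\infty(1/5,5)$ be non-negative and equal to
$1$ on $[1/4,4]$. Put
\[
g_s=\psi_1(r/R)\Bigl(\Xi\bigl((\Theta-\theta_+(s))/\kappa\bigr)
+\Xi\bigl((\theta_-(s)-\Theta)/\kappa\bigr)\Bigr),
\]
taking the value of $\Theta$ modulo $2\pi$ closest to $[\theta_-(s),\theta_+(s)]$.
Since $Xr=0$, the inequalities for $X\Theta$ give $(\partial_s+X)g_s\le0$. The
symbol bounds follow from those for $\Theta/\kappa$ and $X\Theta$. Finally
$g_0=0$ near the support of $\tilde y$, and $g_t=1$ near that of $y'$.
\end{proof}

\section{Proof of Theorem \ref{gen:thm}}
\label{gen:sec}

Let $\lambda=R^2$ and $\Omega=\Delta/L=R^{1/3+5\epsilon}$. We use the following
elementary consequence of the rapid decay of $\rho$. Suppose $U$ has polynomially
bounded variation, and its variation on each interval of length $d\le\Delta$ near
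$R^2$ is $O(\Omega)$. Then $U(\lambda)=U*\rho_d(\lambda)+O(\Omega)$.

By Lemma \ref{zone:lem} this applies to the non-decreasing function $N^\flat$ with
$d=\Delta$. Hence
\begin{equation}
\label{flat:eq}
N^\flat(\lambda)=N^\flat*\rho_\Delta(\lambda)+O(\Omega).
\end{equation}

Next we bound the number of eigenvalues in intervals of length $\Delta'$. The
variation of $N^\sharp$ on an interval is at most $C$ times that of $N$. So
Proposition \ref{smooth:prop} gives $(N^\sharp*\rho_\Delta)'=O(1)$ near $R^2$.
Choose $\sigma\ge0$, not identically zero, with $\hat\sigma\in C_0^\infty(-1,1)$.
By Proposition \ref{long:prop}(a), the function $N^\sharp*\sigma_{\Delta'}$ changes
by $O(\Delta')$ between $\mu$ and $\mu+\Delta'$. Since $\Delta'\le\Delta$, Lemma
\ref{zone:lem} shows that $N^\flat*\sigma_{\Delta'}$ changes by $O(\Omega)$. Also
$\Delta'\le\Omega$, so
\[
\sum_n\int_0^1\sigma\Bigl(s+\frac{\mu-\lambda_n}{\Delta'}\Bigr)ds
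=N*\sigma_{\Delta'}(\mu+\Delta')-N*\sigma_{\Delta'}(\mu)=O(\Omega).
\]
The function $\sigma$ is analytic, so every term with
$\abs{\lambda_n-\mu}\le\Delta'$ is at least $c$. Thus the variation of $N$ on such
an interval is $O(\Omega)$, and so is that of $N^\sharp$.

Now use Proposition \ref{long:prop}(a) again, together with
$\rho_{\Delta'}*\rho_\Delta=\rho_\Delta$, to get
\[
N^\sharp(\lambda)=N^\sharp*\rho_{\Delta'}(\lambda)+O(\Omega)
=N^\sharp*\rho_\Delta(\lambda)+O(\Omega).
\]
Adding \eqref{flat:eq} gives $N(\lambda)=N*\rho_\Delta(\lambda)+O(R^{1/3+5\epsilon})$.
As $\epsilon$ is arbitrarily small, \eqref{smooth:eq} completes the proof. \qed

\section{Proofs of Theorems \ref{con:thm} and \ref{one:thm}}
\label{con:sec}

In this section $B$ is controlled. Propositions \ref{smooth:prop} and
\ref{long:prop}(b) give
\begin{equation}
\label{key:eq}
(N-F_m)*\sigma(\lambda)=O(\lambda^{-m/2-1/4})
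\end{equation}
for all admissible $\sigma$ and all $m\ge1$. In particular $(N-F)*\sigma\to0$.

\subsection*{General flux}

Take an admissible $\sigma\ge0$ with integral $1$. Since $F'$ is bounded, the
argument of the previous section shows that unit intervals contain boundedly many
eigenvalues. Hence $N-N*\sigma$ is bounded, and so is $N-F$.

To prove \eqref{block:eq} it suffices to show that any sequence of indices
$n\to\infty$ has a subsequence along which it holds. We may let $k$ vary in a
bounded set along the sequence, so the result will be uniform in $k$. Because
$N-F$ is bounded and $F'\to p/2b$, we can pass to a subsequence for which
\[
\lambda_{n+j}-\lambda_n\to x_j\quad(j\in\Z),\qquad F(\lambda_n)-n\to c_*.
\]
Here $x_0=0$ and $x_j\to\pm\infty$ as $j\to\pm\infty$. The functions
$(N-F)(\lambda_n+x)$ then converge boundedly and almost everywhere to
\[
U(x)=j+1-c_*-\frac{px}{2b}\qquad(x_j<x<x_{j+1}).
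\]
By \eqref{key:eq} we have $U*\sigma=0$ for all admissible $\sigma$. So $\hat U$ is
supported on the non-zero multiples of $\pi/b$. Since $U$ is bounded, $\hat U$
contains no derivatives of point masses. Therefore $U$ has period $2b$ and mean
zero.

Periodicity means that the number of $x_j$, counted with multiplicity, in any
half-open interval of length $2b$ is $p$. Thus $x_{j+p}=x_j+2b$, which is the first
part of \eqref{block:eq}. The vanishing of the mean gives
\[
0=\int_0^{2b}U\,dx=\sum_{j=0}^{p-1}(2b-x_j)-2bc_*-pb,
\quad\text{that is,}\quad c_*+\frac1{2b}\sum_{j=0}^{p-1}x_j=\frac p2.
\]
As $F(\lambda_{n+j})-n\to c_*+px_j/2b$, this is the second part.

Finally suppose $\lambda_{n-1}\le\lambda<\lambda_n$, so that $N(\lambda)=n$. The
function $F$ is eventually increasing. Hence $F(\lambda)$ lies between the mean of
$F$ over $\lambda_{n-p},\dots,\lambda_{n-1}$ and its mean over
$\lambda_n,\dots,\lambda_{n+p-1}$. These means are $n\mp p/2+o(1)$, which completes
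the proof of Theorem \ref{con:thm}. \qed

\subsection*{One flux quantum}

Let $p=1$ and fix $m$. Define $\mu_n$ by $F_m(\mu_n)=n+\frac12$ for large $n$, and
arbitrarily for the remaining $n$. By Theorem \ref{con:thm} we have
$c_n:=\mu_n-\lambda_n\to0$. We will show that
\begin{equation}
\label{cn:eq}
c_n=O(n^{-m/2-1/4}).
\end{equation}
Choose $\sigma_*$ with $\hat\sigma_*\in C_0^\infty(-\pi/4b,\pi/4b)$ and
$\sigma_*(0)=1$, and put
\[
\sigma(x)=\sigma_*(x)\,\frac{\sin(\pi x/2b)}{\pi x/2b}.
\]
Then $\hat\sigma$ is supported in $\abs t\le3\pi/4b$, while $\sigma(0)=1$ and
$\sigma(2bj)=0$ for integers $j\ne0$.

Let $N_0$ be the counting function of the $\mu_n$. For large arguments
\[
N_0-F_m=\sum_{l\ge1}\frac{\sin\bigl(2\pi l(F_m+\frac12)\bigr)}{\pi l}
\quad\text{almost everywhere},
\]
and the partial sums are bounded. In the convolution $(N_0-F_m)*\sigma(\lambda)$
insert a smooth cut-off to $\abs{\mu-\lambda}\le\lambda^{1/4}$, at a cost of
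$O(\lambda^{-\infty})$, and write $\sigma$ as a Fourier integral. The resulting
phases are $\pm2\pi lF_m(\mu)-t\mu$ with $\abs t\le3\pi/4b$. Use the variable
$\lambda^{-1/4}(\mu-\lambda)$. By \eqref{Fm:eq} the first derivative of each phase
is at least $cl\lambda^{1/4}$ in size, and the higher derivatives are
$O(l\lambda^{1/4})$. Repeated integration by parts gives
$(N_0-F_m)*\sigma=O(\lambda^{-\infty})$.

Combining this with \eqref{key:eq} at $\lambda=\mu_n$ gives
\[
\sum_lA_{nl}\,c_l=(N-N_0)*\sigma(\mu_n)=O(n^{-m/2-1/4}),\qquad
A_{nl}=\int_0^1\sigma(\mu_n-\mu_l+sc_l)\,ds.
\]
We have $\abs{A_{nl}}\le C_M\jb{n-l}^{-M}$ for every $M$, and
$A_{n,n+j}\to\sigma(-2bj)$ for each fixed $j$. Hence
$\sum_l\abs{A_{nl}-\delta_{nl}}\to0$, and the terms with $l<n/2$ are
$O(n^{-\infty})$. It follows that $s_\nu=\sup_{n\ge2^\nu}\abs{c_n}$ satisfies
\[
s_{\nu+1}\le o(1)\,s_\nu+C\,2^{-\nu(m/2+1/4)},
\]
which implies \eqref{cn:eq}.

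It remains to invert $F_m$. By Lemma \ref{hol:lem} and the asymptotic series for
Bessel functions,
\[
F_m(\lambda)\sim\frac{\lambda-\overline V}{2b}
+\sum_{j\ge0}\lambda^{1/4-j/2}w_j(\sqrt\lambda),\qquad w_0=W.
\]
Each $w_j$ is uniformly almost periodic, together with all its derivatives, and
does not depend on $m$ once $m\ge j$. With $\mu=b(2n+1)$, the number $\mu_n$ is a
fixed point of the map $\lambda\mapsto\lambda+\mu-2bF_m(\lambda)$. The derivative of
this map is $O(\lambda^{-1/4})$. Iterating from $\lambda=\mu$ and using Taylor's
formula gives an expansion of the stated form, and \eqref{cn:eq} transfers it to
$\lambda_n$. Two iterations give
\[
\lambda_n=\mu-2b\,W(\sqrt\mu)\,\mu^{1/4}+\overline V
+2b^2W(\sqrt\mu)W'(\sqrt\mu)+O(\mu^{-1/4}).
\]
This proves Theorem \ref{one:thm}. \qed

\section{Proof of Theorem \ref{bs:thm}}
\label{bs:sec}

\emph{Part (i).} The Fourier coefficients of $W(r,\cdot)$ are constant multiples of
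$I_\gamma\abs\gamma^{-3/2}\cos(\abs\gamma r-3\pi/4)$. We claim that, for a suitable
$\gamma\ne0$, there is no $t\in\R$ such that
\begin{equation}
\label{vanish:eq}
I_{l\gamma}\cos(lt-3\pi/4)=0\quad\text{for all integers $l\ge1$}.
\end{equation}
Suppose \eqref{vanish:eq} holds. Whenever $I_{l\gamma}\ne0$ we have
$t/\pi=(4j+1)/4l$ for some integer $j$. So all such $l$ are odd multiples of one
power $2^v$ of $2$. This is impossible if $I_\gamma I_{2\gamma}\ne0$.

If instead $B$ is not controlled, choose $\gamma$ so that $B_\gamma$ has a zero;
this is possible because $B_\gamma$ has mean $b>0$. Let $\nu$ be the distribution of
$h_\gamma$ on the unit circle. Since $h_{l\gamma}=h_\gamma^l$, the moments of $\nu$
are $I_{l\gamma}/\abs\T$. Rotation by $\pi/2^v$ changes the sign of every moment with
$l\ne0$. Hence $\nu$ and its rotation add up to twice the uniform measure, and $\nu$
has a bounded density. However \eqref{dh:eq} shows that $h_\gamma$ has a critical
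point along a closed geodesic. So there are arcs of arbitrarily small length $s$
with measure at least $cs^{1/2}$. This contradiction proves the claim.

By compactness in $t$ modulo $2\pi$, it follows that $\inf_r\osc W(r)>0$. The
function $W$ is uniformly continuous, so Theorem \ref{gen:thm} gives
\[
N(\lambda\pm c\lambda^{1/4},k)=\frac{p\lambda}{2b}
+\Bigl(W(\sqrt\lambda,k)\pm\frac{pc}{2b}+o(1)\Bigr)\lambda^{1/4}
\]
uniformly in $k$. For small $c$ and large $\lambda$ we can therefore find $k_1$ and
$k_2$ with
\[
N(\lambda-c\lambda^{1/4},k_1)>N(\lambda+c\lambda^{1/4},k_2)=:n.
\]
The $n$-th band then contains $[\lambda-c\lambda^{1/4},\lambda+c\lambda^{1/4}]$.
Only finitely many bands meet a bounded interval, so there are finitely many gaps.

For the last statement fix a non-zero $\gamma\in q\Gamma_0\subset\Gamma$. The field
$B=b+s\cos(b\,\gamma\wedge x)$ is $\Gamma_0$-periodic, and \eqref{dh:eq} gives
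$\abs{I_\gamma}=\abs\T\abs{J_1(s/b)}$. This is non-zero for small $s\ne0$. On the
affine space of smooth fields with mean $b$, the function $\abs{I_\gamma}^2$ is
continuous, and it is real-analytic along every line. Hence it is non-zero on an
open dense set. The same is true for $2\gamma$.

\medskip

\emph{Part (ii).} If $\lambda$ lies in a gap then $N(\lambda,k)$ does not depend on
$k$. Theorem \ref{con:thm} then gives
$\lambda^{1/4}\osc W(\sqrt\lambda)\le p+o(1)$. So infinitely many gaps force
$\beta\le p$.

Now suppose $p=1$ and $\beta<\beta'<1$. There are arbitrarily large $\lambda$ for
which the values $F(\lambda,k)$, $k\in\R^2$, fill an interval of length less than
$\beta'$. We have $\partial_\lambda F\to1/2b$ uniformly in $k$. So, after a bounded
change in $\lambda$, we may assume these values lie within $\beta'/2+o(1)$ of an
integer. On the other hand $F(\lambda_n(k),k)=n+\frac12+o(1)$ uniformly in $k$. Hence
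$\lambda$ is not in the spectrum. The spectrum is unbounded above, so there are
infinitely many gaps.

\medskip

\emph{Part (iii).} Take $\Gamma=\Z^2$ and $b=2\pi$, so that $p=1$. For $0<s<1$ let
$\alpha$ be the inverse of the function $y\mapsto(y+s\sin y)/2\pi$, and put
\[
B(x)=\alpha'(x_1)+\alpha'(x_2)-2\pi.
\]
Since $\alpha'=2\pi/(1+s\cos\alpha)$, this field is positive and analytic with mean
$2\pi$, and it tends to a constant as $s\to0$. If $\gamma$ is not on a coordinate
axis then $B_\gamma=b$, so $I_\gamma=0$ by \eqref{dh:eq}. If $\gamma$ is $l$ times a
coordinate vector then \eqref{dh:eq} gives
\[
\abs{I_\gamma}=\Bigl\lvert\int_0^1e^{il\alpha(x)}\,dx\Bigr\rvert
=\frac1{2\pi}\Bigl\lvert\int_0^{2\pi}e^{ily}(1+s\cos y)\,dy\Bigr\rvert,
\]
which vanishes for $\abs l\ge2$. Thus $W(r,k)$ is $\cos(r-3\pi/4)$ times a function
of $k$, and $\beta=0$. Since $W$ does not depend on $V$, part (ii) completes the
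proof. \qed

\end{document}
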